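\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\lhd$}}{\end{proof}}

\newcommand{\CC}{\mathscr C}
\newcommand{\DD}{\mathscr D}
\newcommand{\Oh}{\mathcal O}
\newcommand{\Rt}{\mathcal R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GG}{\mathbb G}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\sgn}{sgn}

\title{Beyond monadic dependence: a dichotomy for conjunctive queries on hereditary graph classes}
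\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A class of graphs, or of binary structures, is \emph{positively dependent} if no conjunctive query defines all bipartite graphs in colorings of its members. Every monadically dependent class has this property. So do some classes on which first-order logic is intractable, such as interval graphs and complements of $K_{t,t}$-free graphs.

We prove that positive dependence is the exact limit of tractability for conjunctive queries on colorings of hereditary classes. A single deterministic algorithm evaluates every existential positive sentence $\phi$ in time $\Oh_{\CC,\phi,\eps}(n^{3+\eps})$ on colorings of every positively dependent class $\CC$. On every other hereditary class the problem is $\mathsf W[1]$-hard. Equivalently, list homomorphism parameterized by the size of the pattern is either fixed-parameter tractable or $\mathsf W[1]$-hard on each hereditary class of hosts.

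Flips and width measures cannot decompose these classes, so the algorithm decomposes the set of candidate solutions instead. It collects a small set of parameters until it either finds a solution or confines all solutions to small balls in an auxiliary graph. We show that if this process fails, then conjunctive queries define all bipartite graphs.
\end{abstract}

\section{Introduction}

Monadic stability and monadic dependence are dividing lines from model theory~\cite{BS85} that govern the complexity of first-order logic on graphs. A class is \emph{monadically dependent} if no first-order formula $\phi(x,y)$ defines all bipartite graphs in vertex-colorings of its members. It is \emph{monadically stable} if no such formula defines all half-graphs.

Grohe, Kreutzer, and Siebertz~\cite{GKS17} proved that first-order model checking is fixed-parameter tractable on nowhere dense classes. Gajarsk\'y et al.~\cite{flipper} characterized monadic stability by the Flipper game, and this led to an algorithm for all monadically stable classes~\cite{DMS23,DEMMPT24}. The conjecture that motivated their work has recently been settled.

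\begin{theorem}[\cite{DMT24,DMT26}]\label{thm:fo}
First-order model checking can be solved in time $\Oh_{\CC,\phi,\eps}(n^{3+\eps})$ on every monadically dependent graph class $\CC$, for every $\eps>0$. It is $\mathsf{AW}[\star]$-hard on every hereditary graph class that is not monadically dependent.
\end{theorem}

Many of the problems that motivate model checking only ask to find a small pattern. These include clique, subgraph isomorphism, list homomorphism, and binary constraint satisfaction with few variables. The corresponding formulas are the \emph{conjunctive queries}, that is, existentially quantified conjunctions of atoms.

For these formulas monadic dependence is not the limit of tractability. Interval graphs are not monadically dependent~\cite{GHK15}, and even induced subgraph isomorphism is $\mathsf W[1]$-hard on them~\cite{MS13}. Yet list homomorphism to reflexive interval graphs is solvable by local consistency. Complements of $K_{2,2}$-free graphs are not monadically dependent either, but cliques are easy to find in them, by Ramsey's theorem. Neither argument resembles the proof of Theorem~\ref{thm:fo}.

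Conjunctive queries have been classified in two other regimes. Grohe~\cite{Gro07} determined the tractable classes of \emph{queries} of bounded arity when the host is arbitrary. Feder, Hell, and Huang~\cite{FHH03} and Bulatov~\cite{Bul11} determined the tractable \emph{fixed hosts} when variables have lists. In this paper the query is the parameter and the host ranges over an arbitrary hereditary class.

\paragraph{Positive dependence.}
A \emph{binary structure} is a finite structure over a fixed finite signature whose relations have arity at most two. A \emph{coloring} expands it by arbitrary unary predicates.

\begin{definition}\label{def:pd}
A class $\CC$ of binary structures is \emph{positively dependent} if every conjunctive query $\phi(x,y)$, possibly using colors, has bounded VC-dimension on the colorings of structures from $\CC$.
\end{definition}

This is monadic dependence with only conjunctive queries allowed. Our main result is the following.

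\begin{theorem}\label{thm:main}
Let $\CC$ be a class of binary structures.
\begin{enumerate}
\item If $\CC$ is positively dependent, then for every $\eps>0$ one can decide in time $\Oh_{\CC,\phi,\eps}(n^{3+\eps})$ whether an existential positive sentence $\phi$ holds in a coloring of an $n$-element structure from $\CC$. The algorithm is deterministic and depends on neither $\CC$ nor $\eps$.
\item If $\CC$ is hereditary and not positively dependent, then evaluating conjunctive queries on colorings of structures from $\CC$ is $\mathsf W[1]$-hard, parameterized by the size of the query.
\end{enumerate}
\end{theorem}

As in~\cite{DMT26}, the hidden constant is not claimed to be computable. The colors are needed in the second item: without them, conjunctive queries are trivial on the class of all bipartite graphs.

Adding the complements of all relations to the signature preserves monadic dependence. Hence Theorem~\ref{thm:main} contains the existential fragment of the algorithm in Theorem~\ref{thm:fo}, with the same exponent and an independent proof. It also applies to both examples above (Proposition~\ref{prop:examples}), and it has the following consequence.

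\begin{corollary}\label{cor:apps}
The first item of Theorem~\ref{thm:main} remains true if $\phi$ may use inequalities $x\ne y$. In particular, subgraph isomorphism, with or without lists, is fixed-parameter tractable on every positively dependent graph class. Moreover, on such a class the number of list homomorphisms or embeddings of a pattern $H$ can be approximated within a factor $1\pm\delta$, with probability at least $2/3$, in time $\Oh_{\CC,H,\eps}(\delta^{-2}n^{3+\eps})$.
\end{corollary}

For classes with a stable edge relation, that is, without large semi-induced half-graphs, the dividing line has a simple description. A \emph{layered $r$-subdivision} of $K_{t,t}$ in a graph consists of vertices $a_i$, $b_j$, and $v^l_{ij}$, for $i,j\in[t]$ and $l\in[r]$, such that
\[
a_i\sim v^1_{i'j'}\iff i=i',\qquad
v^l_{ij}\sim v^{l+1}_{i'j'}\iff (i,j)=(i',j'),\qquad
v^r_{ij}\sim b_{j'}\iff j=j'.
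\]
Here $\sim$ denotes adjacency, and nothing is required of the other pairs.

\begin{theorem}\label{thm:stable}
A graph class with a stable edge relation is positively dependent if and only if for every $r\ge1$ there is $t$ such that no graph in the class contains a layered $r$-subdivision of $K_{t,t}$.
\end{theorem}

Compare this with the characterization of monadic stability in~\cite{flipper}, which forbids subdivided cliques defined by arbitrary quantifier-free formulas in colorings. Here edges and non-edges between consecutive layers may not be exchanged.

Theorem~\ref{thm:main} does not cover universal quantifiers, so it does not subsume Theorem~\ref{thm:fo}. We leave open the analogous classifications for negation-free first-order logic and for relations of arity three or more.

\paragraph{The proof.}
Evaluating a conjunctive query amounts to finding a $k$-clique, which we call a \emph{solution}, in a $k$-partite graph $G$. We use induction on $k$ and on the number $n$ of vertices.

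A set $S$ of parameters splits every part according to neighborhoods in $S$. Choosing one class from each part gives a \emph{box}. By induction on $k$, we can test whether a box contains a clique on every $k-1$ of its parts; we then call it \emph{viable}. Inside a viable box, two vertices are \emph{linked} if they are joined by a walk through each short sequence of parts. This defines a graph $\Gamma(S)$ in which every solution is a clique.

If all balls of some large constant radius in $\Gamma(S)$ are small, we cover the cliques of $\Gamma(S)$ by small sets with little overlap, and recurse. Otherwise we take a large ball and add to $S$ a net for the routes between its vertices. This either reveals a solution or destroys a constant fraction of the routes, so a potential argument bounds the number of rounds.

Two arguments justify the last step. First, if the routes survive and no solution appears, then random routes form a \emph{rigid grid}. Roughly, this is a grid of locally consistent configurations in which no two in general position can be recombined. Second, rigid grids allow conjunctive queries to define all bipartite graphs. The difficulty here is that an inequality $x\le y$ cannot be negated. We recover the missing direction from the rigidity along both diagonals of the grid.

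\paragraph{Related work.}
Separating a graph by neighborhood classes over a few parameters is a central idea of~\cite{flipper}, developed further in~\cite{BBE25,DMPT26}. Our witness sets are modeled on the Tarski--Vaught closure in Flipper's strategy from~\cite{flipper}. Adding witnesses round by round also appears in the progressive algorithms of~\cite{FPST19}. The alternative between a separator and a densely connected pattern is in the spirit of~\cite{PRS94}. We use nets as in~\cite{HW87} and ball growing as in~\cite{AP90}. Simulating an equality by two inequalities is familiar from grid tiling reductions~\cite{MS14}.

Braunfeld et al.~\cite{BDEP23} use primitive positive formulas to study dependence in monotone classes. M\"ahlmann and Siebertz~\cite{MS26} study existential positive transductions within monadically stable classes. Jonsson et al.~\cite{JLVW25} study constraint satisfaction with few variables and large domains, for constraints generated from a fixed language by unary maps.

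\paragraph{Organization.}
Part~\ref{part:prelude} sets up notation and proves the hardness result, the examples, and Theorem~\ref{thm:stable}. Part~\ref{part:grids} shows that positively dependent classes have no large rigid grids. Part~\ref{part:alg} gives the algorithm and proves Corollary~\ref{cor:apps}.

\part{Prelude}\label{part:prelude}

\section{Preliminaries}

We write $[m]=\{1,\dots,m\}$. Graphs are simple, and $N(v)$ is the open neighborhood of $v$. A class is \emph{hereditary} if it is closed under induced substructures. Equalities count as atoms.

\subsection{Lists and VC-dimension}

It is convenient to replace colors by \emph{lists}: every variable of a query is given a set from which its value must be taken. The two formulations are equivalent. A query $\phi(x,y)$ with lists \emph{defines} a bipartite graph $H$ if there are elements $a_u$ and $b_v$, for $u$ and $v$ on the two sides of $H$, such that $\phi(a_u,b_v)$ holds exactly when $uv\in E(H)$. A class fails to be positively dependent if and only if a single query defines every bipartite graph, in suitable members and with suitable lists.

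By the Sauer--Shelah lemma~\cite{Sau72,She72}, a set system of VC-dimension at most $d$ has at most $(|U|+1)^d$ traces on a finite set $U$. It follows that a union of boundedly many relations of bounded VC-dimension has bounded VC-dimension.

A \emph{$k$-partite graph} comes with a partition into independent sets $V_1,\dots,V_k$. We also refer to the indices $i\in[k]$ as \emph{parts}. For $X\subseteq[k]$, an \emph{$X$-clique} is a clique consisting of one vertex from $V_i$ for each $i\in X$. A \emph{solution} is a $[k]$-clique.

Let $\gamma(z_1,\dots,z_k)$ be a conjunction of atoms, with lists in a binary structure. Its \emph{compatibility graph} is the following $k$-partite graph. The part $V_i$ consists of the pairs $(i,u)$ such that $u$ is in the list of $z_i$ and satisfies the atoms involving only $z_i$. For $i\neq j$, the vertices $(i,u)$ and $(j,v)$ are adjacent if $u,v$ satisfy all atoms involving both $z_i$ and $z_j$. Solutions correspond to satisfying assignments of $\gamma$.

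\begin{lemma}\label{lem:compat}
Let $\CC$ be positively dependent and let $\gamma$ be a conjunction of atoms. The compatibility graphs of $\gamma$, over all structures in $\CC$ and all lists, form a hereditary, positively dependent graph class.
\end{lemma}
\begin{proof}
Deleting vertices amounts to shrinking lists. Let $\psi(x,y)$ be a query with lists on a compatibility graph. Distinguish cases according to the part from which each variable takes its value. In each case, every atom of $\psi$ becomes a fixed conjunction of atoms of the original structure, or becomes false. So $\psi$ defines a union of boundedly many relations of bounded VC-dimension.
\end{proof}

\subsection{Homogeneous arrays}

The two coordinates of a point $p=(p_1,p_2)$ are its \emph{row} and its \emph{column}. Two points are in \emph{general position} if they differ in both coordinates. We apply $\sgn$ coordinatewise, with values in $\{-,0,+\}^2$.

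Let $\Lambda$ be a finite set, whose elements we call \emph{layers}. An \emph{array} of order $N$ in a structure is a family of elements $z[p]$, for $z\in\Lambda$ and $p\in[N]^2$. They need not be distinct. A \emph{subarray} is obtained by keeping some rows and some columns. An array is \emph{homogeneous} if the atomic type of $(z[p],z'[p'])$ depends only on $z$, $z'$, and $\sgn(p'-p)$. The finite table listing these types is its \emph{blueprint}. We write $z[P]=\{z[p]:p\in P\}$.

\begin{lemma}\label{lem:ramsey}
Consider arrays of unbounded order with a common set of layers, in binary structures of a common signature. Then they have homogeneous subarrays of every order with one common blueprint.
\end{lemma}
\begin{proof}
Color each pair consisting of two rows and two columns by the atomic type of the tuple of entries at their four intersections. By the product Ramsey theorem~\cite{GRS90}, a large enough array has $N+1$ rows and $N+1$ columns on which this coloring is constant. Discarding the last row and column leaves a homogeneous subarray of order $N$. There are finitely many blueprints, so one occurs for infinitely many $N$, and hence for all $N$.
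\end{proof}

\section{Coordinate systems}

In this section we put the failure of positive dependence into a normal form. The hardness result, the examples, and Theorem~\ref{thm:stable} all follow from it.

A \emph{coordinate system} on $\CC$ consists of a conjunction of atoms $\gamma$ with variable set $\Lambda$, variables $a,b,c\in\Lambda$, and a blueprint. We require that for every $N$, some structure in $\CC$ contains a homogeneous array of order $N$ with this blueprint such that:
\begin{enumerate}[(C1)]
\item for every point $p$, the assignment $z\mapsto z[p]$ satisfies $\gamma$;
\item $a[p]$ depends only on the row of $p$, and $b[p]$ only on its column;
\item if an assignment $z\mapsto z[p_z]$ satisfies $\gamma$, then $p_a,p_c$ share a row and $p_b,p_c$ share a column.
\end{enumerate}
We write $a_i=a[(i,j)]$ and $b_j=b[(i,j)]$. For $P\subseteq[N]^2$, let $\gamma_P(a,b)$ be the query obtained by giving $c$ the list $c[P]$, giving every other variable its whole layer as a list, and quantifying all variables except $a,b$. By (C1)--(C3),
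\begin{equation}\label{eq:coord}
\gamma_P(a_i,b_j)\text{ holds}\iff (i,j)\in P.
\end{equation}

\begin{lemma}\label{lem:coord}
A class has a coordinate system if and only if it is not positively dependent.
\end{lemma}
\begin{proof}
The forward implication is~\eqref{eq:coord}. Conversely, let $\phi(x,y)$ define all bipartite graphs. For every $N$ there are a structure, lists, and elements $a_i,b_j,c_{ij}$, for $i,j\in[N]$, such that
\[
\phi(a_i,c_{i'j'})\iff i=i',\qquad \phi(b_j,c_{i'j'})\iff j=j'.
\]
Let $\gamma$ be the quantifier-free part of $\phi(a,c)\wedge\phi(b,c)$, with disjoint sets of quantified variables. At the point $(i,j)$ place $a_i,b_j,c_{ij}$, together with witnesses for $\phi(a_i,c_{ij})$ and $\phi(b_j,c_{ij})$. Every layer is contained in the lists of the corresponding variable, so (C1)--(C3) hold. These conditions pass to subarrays, and we apply Lemma~\ref{lem:ramsey}.
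\end{proof}

\subsection{Hardness}

\begin{proof}[Proof of Theorem~\ref{thm:main}, second item]
Fix a coordinate system on $\CC$. We reduce from $k$-\textsc{Clique}. Let $H$ be a graph on $[N]$, with $N\ge2$. The structure induced by the entries of the array of order $N$ belongs to $\CC$, by heredity. It has at most $|\Lambda|N^2$ elements and can be computed from the blueprint in polynomial time. Let $P_=$ be the diagonal of $[N]^2$ and let $P_H$ be the set of ordered pairs adjacent in $H$. By~\eqref{eq:coord}, the query
\[
\exists x_1\dots x_k\,\exists y_1\dots y_k\quad\bigwedge_{i}\gamma_{P_=}(x_i,y_i)\ \wedge\ \bigwedge_{i\ne j}\gamma_{P_H}(x_i,y_j)
\]
holds in this structure if and only if $H$ has a $k$-clique.
\end{proof}

\subsection{Examples}

Call a binary relation \emph{$t$-generic} if it meets $A\times B$ for all sets $A,B$ of $t$ elements each. For instance, inequality is $2$-generic.

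\begin{lemma}\label{lem:generic}
Fix $t$. Expanding the structures of a positively dependent class by $t$-generic relations yields a positively dependent class.
\end{lemma}
\begin{proof}
Suppose the expanded class has a coordinate system, and let $E'(z,z')$ be an atom of $\gamma$ that uses a new relation. We claim that $E'(z[p],z'[p'])$ holds for all $p,p'$.

Suppose it fails when $\sgn(p'-p)=q$. By (C1) we have $q\neq(0,0)$, and also $z[p]\ne z[p']$ and $z'[p]\ne z'[p']$ for such pairs of points. Take $2t$ points on a line in direction $q$. Let $A$ consist of the entries of $z$ at the first $t$ points, and $B$ of the entries of $z'$ at the last $t$. Then $|A|=|B|=t$ and $E'$ misses $A\times B$, a contradiction.

So all atoms using new relations can be removed from $\gamma$ without affecting (C3). This gives a coordinate system on the original class, contrary to Lemma~\ref{lem:coord}.
\end{proof}

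\begin{proposition}\label{prop:examples}
The following are positively dependent: every monadically dependent class, the class of complements of $K_{t,t}$-free graphs for each $t$, and the class of interval graphs.
\end{proposition}
\begin{proof}
The first case holds by definition. In the second, the edge relation is $2t$-generic, so we apply Lemma~\ref{lem:generic} to the class of finite sets with no relations.

For interval graphs, it suffices by Lemma~\ref{lem:generic} to consider the reflexive intersection relation, since adjacency is its conjunction with inequality. Order the intervals by their left endpoints. The intersection relation is closed under coordinatewise minimum. Indeed, if $u\le u'$, $v'\le v$, $u$ meets $v$, and $u'$ meets $v'$, then $u$ meets $v'$. Equality and lists are also closed under minimum, and therefore so is every relation $\phi(x,y)$ defined by a query with lists.

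Suppose that $\phi(\alpha_i,\beta_j)$ holds exactly when $i\ne j$, for $i,j\in[3]$. For some $i$ there are $j,j'$ with $\alpha_j>\alpha_i$ and $\beta_{j'}>\beta_i$. The minimum of $(\alpha_i,\beta_{j'})$ and $(\alpha_j,\beta_i)$ is $(\alpha_i,\beta_i)$, a contradiction. So no query defines this bipartite graph.
\end{proof}

\subsection{Classes with a stable edge relation}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
In a layered $r$-subdivision, use the query describing a path through the layers, with the layers as lists. Restricting the list of $v^1$ defines an arbitrary bipartite graph between the $a_i$ and the $b_j$.

Conversely, take a coordinate system. By (C1), variables joined by an equality atom have identical layers, so we identify them. By (C2) and (C3), this does not identify $a$ with $b$.

Consider an atom $E(z,z')$. The adjacency of $z[p]$ and $z'[p']$ does not change when one nonzero coordinate of $\sgn(p'-p)$ is negated. Otherwise, interleaving points along that coordinate gives arbitrarily large half-graphs. So the adjacency depends only on whether the points are equal, share only a row, share only a column, or are in general position. Call the atom \emph{tight} if it fails in general position.

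The variables $a$ and $c$ are connected by tight atoms. Otherwise we could place the component of $a$ at one point and all other variables at a point in general position with it, violating (C3). The same holds for $b$ and $c$, so there is a path of tight atoms from $a$ to $b$.

If an atom $E(z,z')$ on this path holds both within rows and within columns, then the vertices $z[(i,1)]$, $z'[(i,j)]$, and $z[(1,j)]$, for $i,j\ge2$, form a layered $1$-subdivision. Otherwise each atom on the path says ``same row'', ``same column'', or ``same point''. By (C2), the first says ``same row'' and the last says ``same column''. So some ``same row'' atom is followed by zero or more ``same point'' atoms and then by a ``same column'' atom. These give layered $r$-subdivisions of every $K_{t,t}$, for a fixed $r$.
\end{proof}

\part{Obstructions}\label{part:grids}

\section{Rigid grids}

Let $G$ be a $k$-partite graph with $k\ge2$. A \emph{word} from $i$ to $j$ is a sequence of parts $i=i_0,i_1,\dots,i_m=j$ with $1\le m\le2k$ and with consecutive parts distinct. We allow $i=j$.

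\begin{definition}
A \emph{link} from $u\in V_i$ to $v\in V_j$ consists of one walk from $u$ to $v$ in $G$ for each word $i_0\dots i_m$ from $i$ to $j$, whose vertices lie in $V_{i_0},\dots,V_{i_m}$, in this order. A \emph{route} is a nonempty sequence of links, each starting where the previous one ends. Its \emph{length} is the number of links.
\end{definition}

For a link $\lambda$, let $V_i(\lambda)$ be the set of its vertices in $V_i$. This set is nonempty for every $i$.

\begin{definition}
Two links $\lambda,\lambda'$ form a \emph{rigid pair} if:
\begin{enumerate}[(i)]
\item for all $i\ne j$, the sets $V_i(\lambda)$ and $V_j(\lambda')$ are either fully adjacent or fully non-adjacent;
\item the digraph on $[k]$ with an arc $(i,j)$ for each fully non-adjacent pair $V_i(\lambda),V_j(\lambda')$, $i\neq j$, is strongly connected.
\end{enumerate}
A \emph{rigid grid} of order $t$ consists of vertices $a_1,\dots,a_t,b_1,\dots,b_t$ and routes $\rho_{ij}$ from $a_i$ to $b_j$. We require that whenever $i\ne i'$ and $j\ne j'$, every link of $\rho_{ij}$ forms a rigid pair with every link of $\rho_{i'j'}$.
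\end{definition}

The goal of this section is the following.

\begin{proposition}\label{prop:grids}
Let $\DD$ be a positively dependent graph class, and let $k\ge2$ and $r\ge1$. There is $t$ such that no $k$-partite graph in $\DD$ contains a rigid grid of order $t$ with routes of length at most $r$.
\end{proposition}

Suppose that there are such grids of every order. We will define all bipartite graphs by one query.

\subsection{Homogenizing the grids}

The \emph{shape} of a route is the sequence of parts containing the endpoints of its links. By Ramsey's theorem we may assume that all routes in all the grids have the same shape, say of length exactly $r$.

Let $T$ be the following template graph, whose vertices are labeled by parts. It has vertices $c_0,\dots,c_r$, labeled according to the shape. For each $l\in[r]$ and each word between the labels of $c_{l-1}$ and $c_l$, it has a separate path from $c_{l-1}$ to $c_l$ labeled by that word. We say that the vertices and edges of these paths \emph{belong to link $l$}. A route of our shape is a part-preserving homomorphism from $T$ to $G$. So a rigid grid is an array whose layers are the vertices of $T$. By Lemma~\ref{lem:ramsey}, we may assume that all these arrays are homogeneous, with one blueprint.

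Use this blueprint to define an infinite graph $\GG$ with vertices $z[p]$, for $z\in V(T)$ and $p\in\Q^2$. These vertices are formally distinct, except that $c_0[p]=a_{p_1}$ depends only on the row and $c_r[p]=b_{p_2}$ only on the column. Every finite subset of $\GG$ maps into a graph from $\DD$, preserving both adjacency and non-adjacency. Such a map preserves and reflects the truth of equality-free queries, if the lists are replaced by their images. It therefore suffices to define all bipartite graphs in $\GG$, by one equality-free query with finite lists.

Let $Q=\{+,-\}^2$. The graph $\GG$ has the following properties.
\begin{enumerate}[(G1)]
\item If $zz'$ is an edge of $T$, then $z[p]\sim z'[p]$ for every $p$.
\item For every link $l$ and parts $i\ne j$ there is a set $F_l(i,j)\subseteq Q$ with the following property. If $z,z'$ are layers of link $l$ in parts $i,j$, and $p,p'$ are in general position, then
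\[
z[p]\not\sim z'[p']\iff\sgn(p'-p)\in F_l(i,j).
\]
In particular, $F_l(j,i)=-F_l(i,j)$.
\item For every $l$ and every $q\in Q$, the digraph $D_{l,q}=\{(i,j):q\in F_l(i,j)\}$ is strongly connected.
\end{enumerate}
Indeed, (G1) holds because routes consist of walks. Properties (G2) and (G3) are the two conditions in the definition of a rigid pair, combined with homogeneity.

We call a family of relations \emph{definable} if one equality-free query defines each member in $\GG$, for suitable finite lists. A variable with value $z[p]$ is said to \emph{sit at} $p$. A \emph{register} is a variable ranging over vertices $a_x$, and we identify its value with the number $x$.

\subsection{Chains and ports}

A finite set $P\subseteq\Q^2$ is a \emph{chain} if it is the graph of a strictly increasing or strictly decreasing function. Let $\theta_P$ be the conjunction with one variable for each layer $z$, having the list $z[P]$, and with one atom for each edge of $T$. By (G1), it is satisfied whenever all variables sit at the same point.

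\begin{claim}\label{cl:chain}
Let $P$ be a chain. In every assignment satisfying $\theta_P$, the variables $c_0,\dots,c_r$ sit at one point. Moreover, for every link $l$ and part $j$, some layer of link $l$ in part $j$ also sits at this point. This layer depends only on $l$, $j$, and on whether $P$ is increasing or decreasing.
\end{claim}
\begin{claimproof}
Let $q=(+,+)$ if $P$ is increasing and $q=(+,-)$ otherwise. Differences of distinct points of $P$ have sign $q$ or $-q$. By (G3), there is a word from the part of $c_{l-1}$ to the part of $c_l$ that visits $j$ and follows arcs of $D_{l,q}$; it needs at most $2(k-1)$ steps. By (G2), the row never increases along the corresponding path of $T$. Similarly, there is a path that follows $D_{l,-q}$, along which the row never decreases. So $c_{l-1}$ and $c_l$ sit at the same point, and so do all layers on the first path.
\end{claimproof}

Thus $\theta_P$ defines the relation $\{(a_x,b_y):(x,y)\in P\}$. Taking $P$ on the diagonal, we can copy the index of a variable $b_y$ into a register. By composition, \emph{all strictly monotone maps between finite sets of register values are definable}. This includes the decreasing maps.

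Let $h\in\{1,2\}$ and $s\in\{+,-\}$. A part $i$ has the \emph{port} $(h,s)$ in link $l$ if, for some $j\neq i$, there are $q\in Q\setminus F_l(i,j)$ and $q'\in F_l(i,j)$ that differ only in coordinate $h$, with $q_h=s$. A port lets us compare one coordinate of a point with a register, in one direction. Call a point \emph{near-integral} if both coordinates are within $1/4$ of integers, and write $\lfloor\cdot\rceil$ for rounding.

\begin{claim}\label{cl:port}
Let $z$ be a layer of link $l$ whose part has the port $(h,s)$ in $l$. Then the relations
\[
\bigl\{(z[p],x):p\in P,\ x\in[m],\ s\cdot(x-\lfloor p_h\rceil)\ge0\bigr\}
\]
are definable, where $P$ is a finite set of near-integral points and $x$ is a register.
\end{claim}
\begin{claimproof}
Let $j,q,q'$ witness the port, and let $\bar h=3-h$. Choose an increasing chain $C=\{p^x:x\in[m]\}$ such that $p^x_h=x+s/2$, and such that $p^x_{\bar h}-p_{\bar h}$ has sign $q_{\bar h}$ for all $x\in[m]$ and $p\in P$. The map $x\mapsto p^x_1$ is increasing. So by this map and Claim~\ref{cl:chain}, applied to $C$, we can force a variable $z'$ from a layer of link $l$ in part $j$ to sit at $p^x$.

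Now add the atom $E(z,z')$. If $s\cdot(x-\lfloor p_h\rceil)\ge0$, then $\sgn(p^x-p)=q$, and otherwise $\sgn(p^x-p)=q'$. By (G2), the atom holds exactly in the first case.
\end{claimproof}

\subsection{Blocks}

A pair of parts $i,j$ is \emph{tight} in link $l$ if $F_l(i,j)=Q$. An edge of $T$ is \emph{tight} if its parts form a tight pair in its link. A tight edge is never satisfied by two points in general position. A \emph{block} is a connected component of the spanning subgraph of $T$ formed by the tight edges.

A block \emph{has} the port $(h,s)$ if it contains a layer of some link $l$ whose part has this port in $l$. It \emph{reads} coordinate $h$ if it has both ports $(h,+)$ and $(h,-)$, or $h=1$ and it contains $c_0$, or $h=2$ and it contains $c_r$. Call a block \emph{universal} if it contains both $c_0$ and $c_r$, or if it reads one coordinate and has a port in the other. Note that a block that reads both coordinates is universal.

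\begin{claim}\label{cl:functions}
If there is a universal block $K$, then the graphs of all functions $f\colon[m]\to[m]$, for all $m$, are definable as relations between registers.
\end{claim}
\begin{claimproof}
Let $\kappa_P$ be the conjunction of the tight edges of $K$, where each layer $z$ of $K$ has the list $z[P]$. It is satisfied when all variables sit at one point.

Suppose first that $K$ contains $c_0$ and $c_r$. Let $P=\{(f(y),y):y\in[m]\}$. The points of $P$ have distinct columns, so in a satisfying assignment of $\kappa_P$ all variables sit in one row. Hence $\kappa_P$ defines $\{(a_{f(y)},b_y):y\in[m]\}$. It remains to copy $b_y$ into a register.

Suppose now that $K$ reads $h$ and has a port in $\bar h=3-h$. Let $P=\{p^x:x\in[m]\}$, where
\[
p^x_h=x\qquad\text{and}\qquad p^x_{\bar h}=f(x)+\frac{x}{5m}.
\]
These points are near-integral and pairwise in general position. So $\kappa_P$ forces all variables of $K$ to sit at one point $p^x$. As $K$ reads $h$, we can force a register to equal $x$: we use $c_0$, or $c_r$, or two applications of Claim~\ref{cl:port}. The port in $\bar h$ then defines one of the relations $y\ge f(x)$ and $y\le f(x)$, with a direction independent of $f$. Apply this also to the function $m+1-f$, and compose with the decreasing map $y\mapsto m+1-y$. This defines the opposite inequality. The conjunction of the two defines $y=f(x)$.
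\end{claimproof}

\begin{claim}\label{cl:universal}
There is a universal block.
\end{claim}
\begin{claimproof}
Suppose not. We show by induction on $l$ that the block of $c_l$ reads coordinate $1$. This holds for $l=0$. For $l=r$ it is a contradiction, since the block of $c_r$ also reads coordinate $2$.

Fix a link $l$, and partition $[k]$ into \emph{classes}, the connected components of the graph of tight pairs of $l$. If there is only one class, then some word of link $l$ uses only tight pairs. In that case $c_{l-1}$ and $c_l$ are in the same block, and we are done. So assume that there are at least two classes. A class has a port if one of its parts does.

For each class $C$, some block contains a layer of link $l$ in every part of $C$, and thus has all the ports of $C$. This is clear if $|C|=1$. Otherwise, take a closed walk of length $2(|C|-1)$ through $C$ along tight pairs, and extend it to a word by at most one step at each end. If the part of $c_{l-1}$ is in $C$, we may start the closed walk there, so that the block contains $c_{l-1}$. Symmetrically, if the part of $c_l$ is in $C$, we may instead choose the block to contain $c_l$.

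Let $C$ be a class and $q\in Q$. By (G3), there are $i\in C$ and $j\notin C$ with $q\in F_l(i,j)$, and $F_l(i,j)\ne Q$ because this pair is not tight. Move from $q$ to an element of $Q\setminus F_l(i,j)$, changing one coordinate at a time and each at most once. The first step that leaves $F_l(i,j)$ shows that $i$ has the port $(1,-q_1)$ or the port $(2,-q_2)$. Since this holds for every $q$, the class $C$ has both ports in some coordinate $h(C)$. As no block is universal, $C$ has no port in the other coordinate.

If $F_l(i,j)\notin\{\emptyset,Q\}$, then $i$ and $j$ have ports in a common coordinate, because $F_l(j,i)=-F_l(i,j)$. By (G3), such pairs connect all the classes. So $h(C)$ is the same coordinate $h$ for all $C$, and the blocks of $c_{l-1}$ and $c_l$ both read $h$. The block of $c_{l-1}$ reads coordinate $1$ and is not universal. Hence $h=1$.
\end{claimproof}

\begin{proof}[Proof of Proposition~\ref{prop:grids}]
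By Claims~\ref{cl:functions} and~\ref{cl:universal}, all functions are definable. Let $H$ be a bipartite graph with at least one edge. For large enough $m$, identify each side with a subset of $[m]$ and list the edges, with repetitions, as $(f(e),g(e))$ for $e\in[m]$. Then $\exists e\,(x=f(e)\wedge y=g(e))$ defines $H$. The query does not depend on $H$, which contradicts positive dependence.
\end{proof}

\part{The algorithm}\label{part:alg}

In this part we prove the following theorem, and derive the remaining results from it.

\begin{theorem}\label{thm:clique}
There is a deterministic algorithm that finds a solution in a given $k$-partite graph, or reports that none exists. On every hereditary, positively dependent graph class $\DD$ it runs in time $\Oh_{\DD,k,\eps}(n^{3+\eps})$, for every $\eps>0$.
\end{theorem}

\section{Refining the parameters}

Fix integers $k,R\ge2$ and a $k$-partite graph $G$ with $n\ge2$ vertices. Logarithms are in base $2$.

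\subsection{Boxes, witnesses, and the link graph}

Let $S\subseteq V(G)$. An \emph{$S$-class} is a maximal set of vertices in one part that have the same neighbors in $S$. An \emph{$S$-box} is a union of $k$ such classes, one from each part. It is \emph{viable} if it contains a $([k]\setminus\{i\})$-clique for every $i\in[k]$. For every viable $S$-box choose $k$ such cliques, its \emph{witnesses}. The \emph{witness set} $W(S)$ is the union of all chosen cliques. Thus the witnesses of a viable box contain an $X$-clique for every $X\subsetneq[k]$.

A link is \emph{$S$-viable} if all its vertices lie in one viable $S$-box. This box is unique, since a link meets every part. Let $\Gamma(S)$ be the graph on $V(G)$ in which distinct vertices are adjacent if an $S$-viable link joins them. Let $\Rt(S)$ be the set of routes of length at most $2R$ all of whose links are $S$-viable. Let $N_S(a,b)$ count the routes in $\Rt(S)$ from $a$ to $b$.

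\begin{lemma}\label{lem:basic}
Every solution is a clique in $\Gamma(S)$. If $S\subseteq S'$, then every $S'$-viable link is $S$-viable, and so $\Rt(S')\subseteq\Rt(S)$.
\end{lemma}
\begin{proof}
The $S$-box containing a solution is viable, and every word can be followed inside the solution. For the second statement, a viable $S'$-box is contained in an $S$-box, which is then viable.
\end{proof}

Let $L=L(k,R)$ bound the number of vertex occurrences in all the walks of a route of length at most $2R$. Writing $\mathrm H(m)=1+\frac12+\dots+\frac1m$, with $\mathrm H(0)=0$, we define the potential
\[
\Phi(S)=\sum_{a,b\in V(G)}\mathrm H\bigl(N_S(a,b)\bigr).
\]
Since $N_S(a,b)\le n^{\Oh_{k,R}(1)}$, we have $0\le\Phi(S)\le\Oh_{k,R}(n^2\log n)$.

A ball of radius $R$ in $\Gamma(S)$ is \emph{large} if it has more than $n^{1-1/R}$ vertices. Let $A$ be a large ball. It has at least two vertices, so $N_S(a,b)\ge1$ for all $a,b\in A$, even if $a=b$. Let $\nu$ be the following distribution on $\Rt(S)$: choose $a,b\in A$ independently and uniformly, and then a uniformly random route in $\Rt(S)$ from $a$ to $b$. Let $\mu(v)$ be the expected number of occurrences of $v$ in a route drawn from $\nu$, and extend $\mu$ additively to sets. A set $U\subseteq V(G)$ is a \emph{net} for $(S,A)$ if
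\[
\mu\bigl(N(u)\mathbin{\triangle}N(u')\bigr)<\frac1{\log n}\qquad\text{whenever $u,u'$ lie in the same $U$-class.}
\]

\subsection{The refinement step}

The next lemma is the only place where Proposition~\ref{prop:grids} is used.

\begin{lemma}\label{lem:progress}
Let $\DD$ be positively dependent. There are $\eta>0$ and $n_0$, depending only on $\DD,k,R$, with the following property. Let $G\in\DD$ have $n\ge n_0$ vertices, let $A$ be a large ball of $\Gamma(S)$, and let $U$ be a net for $(S,A)$. Put
\[
S'=S\cup U\cup W(U).
\]
Then either $S'\cup W(S')$ contains a solution, or $\Phi(S')\le\Phi(S)-\eta\,n^{2-2/R}$.
\end{lemma}
\begin{proof}
Take $t$ from Proposition~\ref{prop:grids} for $r=2R$, and let $\eta=1/(2t^2)$. Assume that $S'\cup W(S')$ contains no solution. Say that a route \emph{survives} if it belongs to $\Rt(S')$. We have $\mathrm H(m)-\mathrm H(m')\ge(m-m')/m$ for $m\geq 1$ and $0\le m'\le m$. By Lemma~\ref{lem:basic},
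\[
\Phi(S)-\Phi(S')\ \ge\ \sum_{a,b\in A}\Bigl(1-\frac{N_{S'}(a,b)}{N_S(a,b)}\Bigr)\ =\ |A|^2\cdot\Pr_{\rho\sim\nu}[\rho\text{ does not survive}].
\]
If the last probability is at least $\eta$, we are done. Suppose it is less than $\eta$. We will construct a rigid grid of order $t$.

An $S'$-viable link $\lambda$ is also $U$-viable. Let $\lambda^+$ consist of the vertices of $\lambda$ and of the witnesses of its $U$-box. A vertex \emph{splits} $\lambda$ if it is adjacent to exactly one of some two vertices of $\lambda^+$ that lie in the same part.

\begin{claim}\label{cl:rigid}
If $\lambda,\lambda'$ are $S'$-viable links and no vertex of either splits the other, then they form a rigid pair.
\end{claim}
\begin{claimproof}
Let $u,\tilde u\in V_i(\lambda)$ and $v,\tilde v\in V_j(\lambda')$. As there is no splitting, $u\sim v\iff\tilde u\sim v\iff\tilde u\sim\tilde v$. This is condition~(i).

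For~(ii), partition $[k]$ into nonempty sets $X$ and $Y$. We must find an arc from $X$ to $Y$. Let $(w_i)_{i\in X}$ be an $X$-clique among the witnesses of the $U$-box of $\lambda$. Let $(w'_j)_{j\in Y}$ be a $Y$-clique among the witnesses of the $S'$-box of $\lambda'$. Their union lies in $S'\cup W(S')$, so it is not a solution. Hence $w_i\not\sim w'_j$ for some $i\in X$ and $j\in Y$.

Take any $v\in V_j(\lambda')$. It is in the $S'$-class of $w'_j$, and $w_i\in W(U)\subseteq S'$. Therefore $v\not\sim w_i$. As $v$ does not split $\lambda$, it has no neighbor in $V_i(\lambda)$. So $(i,j)$ is an arc.
\end{claimproof}

Fix a surviving route $\rho$. Splitting a link of $\rho$ means distinguishing one of at most $C=2R(L+k^2)^2$ pairs of vertices, and each of these pairs lies in one $U$-class. Since $U$ is a net, a route drawn from $\nu$ contains a vertex that splits a link of $\rho$ with probability at most $C/\log n$.

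Now choose $a_1,\dots,a_t,b_1,\dots,b_t\in A$ independently and uniformly. Given these, choose independently for each $i,j$ a uniformly random route $\rho_{ij}\in\Rt(S)$ from $a_i$ to $b_j$. Each $\rho_{ij}$ has distribution $\nu$. Moreover, $\rho_{ij}$ and $\rho_{i'j'}$ are independent when $i\ne i'$ and $j\ne j'$.

The probability that some $\rho_{ij}$ does not survive is less than $t^2\eta=1/2$. The probability that, for some $i\ne i'$ and $j\ne j'$, the route $\rho_{ij}$ survives and has a link split by a vertex of $\rho_{i'j'}$ is at most $t^4C/\log n$. For large enough $n_0$, this is at most $1/2$. So for some outcome neither event occurs. By Claim~\ref{cl:rigid}, this outcome is a rigid grid of order $t$, contrary to the choice of $t$.
\end{proof}

\subsection{Computing nets}

There are too many routes to list within our time bound, but we can count them.

\begin{lemma}\label{lem:compute}
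Suppose the viable $S$-boxes are given, and there are $m$ of them. In time $\Oh_{k,R}((m+1)\,n^3\log^{\Oh(1)}n)$ one can compute $\Gamma(S)$ and, if it has a large ball, a large ball $A$ and a net for $(S,A)$ of size $\Oh_{k,R}(\log^2n)$.
\end{lemma}
\begin{proof}
Introduce an indeterminate $x_v$ for each vertex $v$. The \emph{monomial} of a link or a route is the product of the $x_v$ over all vertex occurrences in its walks. Let $M$ be the adjacency matrix of $G$. For a viable box $B$, let $X_i$ be the diagonal matrix with entries $x_v$ for $v\in B\cap V_i$, and zero elsewhere. The walks in $B$ that follow a word $i_0\dots i_s$ are enumerated by
\[
X_{i_0}MX_{i_1}M\cdots MX_{i_s}.
\]
Take the entrywise product of these matrices over all words from $i$ to $j$, and then sum over $i$, $j$, and $B$. The result $Z(x)$ enumerates the $S$-viable links by their endpoints, and $Y(x)=\sum_{l=1}^{2R}Z(x)^l$ enumerates $\Rt(S)$. This describes an arithmetic circuit of size $\Oh_{k,R}((m+1)n^3)$. Evaluating it at $x=\mathbf 1$ gives $\Gamma(S)$ and all numbers $N_S(a,b)$. Breadth-first search then finds a large ball $A$, if there is one.

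Let $N^*=\max_{a,b\in A}N_S(a,b)$, and define
\[
\Psi(x)=\sum_{a,b\in A}\Bigl\lceil\frac{N^*}{N_S(a,b)}\Bigr\rceil Y_{ab}(x),\qquad
\tilde\mu(v)=\frac{1}{N^*|A|^2}\cdot\frac{\partial\Psi}{\partial x_v}(\mathbf 1).
\]
Differentiating a monomial at $\mathbf 1$ counts the occurrences of $v$, so $\mu\le\tilde\mu\le2\mu$. By the theorem of Baur and Strassen~\cite{BS83}, a backward pass through the circuit computes all partial derivatives with a constant-factor overhead. Both passes consist of $\Oh_{k,R}(1)$ stages of sums and products of matrices, and $m\le n^k$. So all integers involved have $\Oh_{k,R}(\log n)$ bits.

Consider those sets $N(u)\mathbin{\triangle}N(u')$ whose $\tilde\mu$-weight is at least $1/\log n$. There are at most $n^2$ of them, and any set that meets all of them is a net. The total $\tilde\mu$-weight is at most $2L$. So in every nonempty subfamily, some vertex belongs to at least a $1/(2L\log n)$ fraction of the sets. The greedy algorithm thus meets all the sets in $\Oh(L\log^2n)$ steps, each taking $\Oh(n^3)$ operations.
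\end{proof}

\section{Finalizing the argument}

When there is no large ball, we use a standard ball-growing argument~\cite{AP90}.

\begin{lemma}\label{lem:cover}
If $\Gamma(S)$ has no large ball, then in time $\Oh_R(n^3)$ one can compute sets $A_1,A_2,\ldots\subseteq V(G)$ such that every solution is contained in one of them, and
\[
\max_i|A_i|\le n^{1-1/R},\qquad\sum_i|A_i|\le n^{1+1/R}.
\]
\end{lemma}
\begin{proof}
While the graph $\Gamma(S)$ is nonempty, choose a vertex and let $B_0\subseteq\dots\subseteq B_R$ be the balls around it in the remaining graph. There is $j<R$ with $|B_{j+1}|\le n^{1/R}|B_j|$. Output $B_{j+1}$ and delete $B_j$. The output sets lie in balls of radius $R$ and the deleted sets are disjoint, which gives both bounds. A solution is a clique of $\Gamma(S)$, so it lies in the set that is output when the first of its vertices is deleted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
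For each $R\ge2$ we define a recursive procedure $\mathsf{Solve}_R$. Inputs with $k=1$ or $n\le1$ are solved directly. Otherwise, set $S=\emptyset$ and perform at most $\lceil n^{3/R}\rceil$ \emph{rounds} of the following form.
\begin{enumerate}
\item Compute the viable $S$-boxes and $W(S)$. This takes $k$ calls for each box, on $(k-1)$-partite induced subgraphs. Search $S\cup W(S)$ for a solution by brute force, and return it if one is found.
\item If $\Gamma(S)$ has no large ball, compute the sets $A_i$ of Lemma~\ref{lem:cover} and call $\mathsf{Solve}_R$ on each $G[A_i]$. Return a solution if one is found, and otherwise report that none exists.
\item Otherwise compute a large ball and a net $U$ by Lemma~\ref{lem:compute}. Compute $W(U)$ as in the first step, and replace $S$ by $S\cup U\cup W(U)$.
\end{enumerate}
If the rounds are exhausted, solve the instance by brute force. Every recursive call has fewer parts, or the same parts and fewer vertices. So the procedure terminates, and by Lemma~\ref{lem:cover} it is correct on all inputs.

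We bound its running time on $\DD$. All hidden constants depend only on $\DD,k,R$. Let $d\ge1$ bound the VC-dimension of the edge relation on $\DD$, and put $\beta=8dk^2/R$. For $j\le k$, let $T_j(n)$ be the maximum running time on $j$-partite graphs in $\DD$ with at most $n$ vertices. As $\DD$ is hereditary, all recursive calls stay in $\DD$.

First, the rounds are exhausted only when $n$ is bounded. Indeed, if they are exhausted and $n\ge n_0$, then by Lemma~\ref{lem:progress} every round except possibly the last decreases $\Phi$ by at least $\eta n^{2-2/R}$. This gives
\[
(n^{3/R}-1)\cdot\eta\,n^{2-2/R}\le\Phi(\emptyset)=\Oh(n^2\log n),
\]
which fails for large $n$.

By the Sauer--Shelah lemma, there are at most $(|U|+1)^{dk}$ boxes over any set $U$. So each round adds only $(\log n)^{\Oh(1)}$ vertices to $S$, and $|S|=\Oh(n^{4/R})$ throughout. Hence the number of $S$-boxes and the size of $S\cup W(S)$ are $\Oh(n^{4dk/R})$. The brute-force search in the first step tests $\Oh(n^{4dk^2/R})$ tuples. Summing over the rounds and using Lemma~\ref{lem:compute}, the time spent on a $j$-partite input, apart from the calls on the graphs $G[A_i]$, is
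\[
\Oh\bigl(n^\beta\,(n^3+T_{j-1}(n))\bigr).
\]

We show by induction on $j$ that $T_j(n)=\Oh(n^c)$, where $c=3+j\beta$. This is clear for $j=1$. For $j\ge2$, the displayed time is at most $C_1n^c$ for some constant $C_1$. Since $c\ge3$, Lemma~\ref{lem:cover} gives
\[
\sum_i|A_i|^c\ \le\ n^{1+1/R}\cdot n^{(1-1/R)(c-1)}\ =\ n^{c-(c-2)/R}\ \le\ \tfrac12n^c
\]
for all $n\ge2^R$. By induction on $n$ we obtain $T_j(n)\le C_2n^c$, where $C_2\ge2C_1$ is large enough to cover the bounded values of $n$.

For $R>8dk^3/\eps$, the exponent $3+k\beta$ is less than $3+\eps$. Finally, run all the procedures $\mathsf{Solve}_R$ in an interleaved fashion, giving the $R$th a $2^{-R}$ share of the steps, and return the first answer. This algorithm depends on neither $\DD$ nor $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, first item]
Write $\phi$ as a disjunction of conjunctive queries. For each of them, build its compatibility graph, which has $\Oh_\phi(n)$ vertices. By Lemma~\ref{lem:compat}, Theorem~\ref{thm:clique} applies to it.
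\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
By Lemma~\ref{lem:generic}, we may add inequality to the signature. This proves the first two statements.

For counting we use a theorem of Dell, Lapinskas, and Meeks~\cite{DLM22}. Suppose a $k$-uniform hypergraph on $n$ vertices is accessed through queries that ask whether some hyperedge has one vertex in each of $k$ given disjoint sets. Then the number of hyperedges can be approximated within $1\pm\delta$, with probability at least $2/3$, using $\delta^{-2}(\log n)^{\Oh_k(1)}$ queries and $\delta^{-2}n(\log n)^{\Oh_k(1)}$ additional time. Apply this to the hypergraph of solutions of the compatibility graph. Each query is answered by $k!$ calls to Theorem~\ref{thm:clique} on induced subgraphs, one for each way to match the given sets with the parts.
\end{proof}

\end{document}
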